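\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=2.5cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\F}{\mathbf F}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\V}{\mathbf V}
\newcommand{\R}{\mathrm R}
\newcommand{\sA}{\mathscr A}
\newcommand{\sB}{\mathscr B}
\newcommand{\sF}{\mathscr F}
\newcommand{\sG}{\mathscr G}
\newcommand{\sK}{\mathscr K}
\newcommand{\sL}{\mathscr L}
\newcommand{\sM}{\mathscr M}
\newcommand{\sN}{\mathscr N}
\newcommand{\sO}{\mathscr O}
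\newcommand{\sX}{\mathscr X}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\LC}{\mathrm{LC}}
\newcommand{\GH}{\mathrm{GH}}
\newcommand{\HT}{\mathrm{HT}}
\newcommand{\iso}{\xrightarrow{\sim}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spd}{Spd}

\title[Full faithfulness of Scholze's functor]{$p$-adic \'etale cohomology of Drinfeld space and full faithfulness of Scholze's functor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a finite extension of $\Q_p$. We prove that Scholze's $p$-adic Jacquet--Langlands functor is fully faithful on the admissible representations of $\GL_n(F)$ that are injective over a compact open subgroup of $\SL_n(F)$, a class containing the completed cohomology of definite groups. This stays true if one keeps only the Galois action and the action of an arbitrarily small open subgroup of $D^*$. The dual of the representation is recovered as the Galois invariants in the \'etale cohomology of Drinfeld space with coefficients in the dual of its transfer. There is no restriction on $p$, $n$ or $F$.

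The main new input is that the quotient by $D^*$ of the square of the Lubin--Tate tower has perfectoid residue fields away from the diagonal of the period domain, already over a discretely valued base field.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fix a prime $p$ and a finite extension $F$ of $\Q_p$. With constant coefficients, the $p$-adic \'etale cohomology of Drinfeld spaces \cite{CDN3}, and of more general period domains \cite{CDHN,PY}, is made of generalized Steinberg representations. To see the $p$-adic local Langlands correspondence one has to use the towers above these domains, or the local systems that they define. For $\GL_2(\Q_p)$ this was done by Colmez, Dospinescu and Nizio{\l} \cite{CDN1,CDN2}, who obtain the correspondence from Galois multiplicity spaces in the cohomology of the Drinfeld tower. Their arguments rely on features of that particular group.

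For $\GL_n(F)$, Scholze \cite{SLT} used the cohomology of the Gross--Hopkins period domain to send admissible representations of $\GL_n(F)$ to admissible representations of $D^*$ with a Galois action, where $D$ is the division algebra of invariant $1/n$. His functor is compatible with completed cohomology \cite{SLT,Liu} and with duality \cite{HM}. For it to define a correspondence, one needs to know that it does not lose information.

We prove this for representations that are injective over a compact open subgroup, and we give a formula for the inverse. Such a representation turns out to be determined by very little: in the non-Eisenstein case, by a Galois representation on a finitely generated module over the Iwasawa algebra of any compact open subgroup of $D^*$. The formula for the inverse has the shape of the theorem of \cite{CDN1}, in every dimension and over every $F$, but for families rather than single representations. The closest earlier statement that we know is the computation by Pa\v{s}k\=unas \cite{Pas} of the endomorphism rings of injective representations of $\GL_2(\Q_p)$ through Colmez's functor. Our proof is local and uses no classification of representations.

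\subsection{Notation}\label{notation}
Let $C$ be the completion of an algebraic closure of $F$ and $\breve F\subset C$ the completion of the maximal unramified extension. We write $\sG_k$ for the absolute Galois group of a field $k$, and $I_F\subset W_F\subset\sG_F$ for the inertia and Weil groups. Let $n\geq2$, and set
$$d=n-1,\qquad G=\GL_n(F),\qquad J=D^*,\qquad R=\Z/p^m .$$
Representations are smooth, with coefficients in $R$ unless stated otherwise, and $(-)^\vee$ is the Pontryagin dual. If $J'\subset J$ is an open subgroup, $\mathrm D(J')$ is the derived category of its representations.

The Lubin--Tate space at infinite level $\sM$ has two period maps over $\breve F$,
$$\PP\xleftarrow{\ \pi_\GH\ }\sM\xrightarrow{\ \pi_\HT\ }\HH .$$
Here $\PP$ is the projective space and $\HH$ is the Drinfeld space, both of dimension $d$. The first map is a $G$-torsor and the second one is a $J$-torsor. A representation $\pi$ of $G$ thus gives an \'etale sheaf $\sF_\pi$ on $\PP$, and Scholze's functor is
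$$S(\pi)=\R\Gamma(\PP_C,\sF_\pi)\in\mathrm D(J),\qquad S^i(\pi)=H^i(\PP_C,\sF_\pi).$$
The group $W_F$ acts on the object $S(\pi)$. Likewise, a bounded complex $\tau$ of representations of $J$ gives a complex $\sL_\tau$ of \'etale sheaves of $R$-modules on $\HH_C$, and we set
$$H^i(\HH_C,\tau^\vee):=\Ext^i_{\HH_C}(\sL_\tau,R).$$
When $\tau$ is a representation, this is the continuous \'etale cohomology of the profinite local system defined by $\tau^\vee$ and the Drinfeld tower. It equals $\Ext^i(\sL_\tau,\Q_p/\Z_p)$ computed in abelian sheaves, so it does not depend on $m$.

\begin{definition}
A representation $\Pi$ of $G$ is \emph{locally cofree} if it is admissible, free over $R$, and $\Pi/p$ is injective as an $\F_p$-representation of some compact open subgroup of $\SL_n(F)$.
\end{definition}

For instance, the space $\LC(\Delta\backslash\mathrm{PGL}_n(F),R)$ of locally constant functions is locally cofree for every cocompact lattice $\Delta$. So are the completed cohomology of a definite unitary group or quaternion algebra at a split place, and its direct summands.

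\subsection{The main result}
We start from the following theorem.

\begin{theorem}[Scholze {\cite[Th.\ 1.1, Th.\ 3.2]{SLT}}]\label{scholze}
Let $\pi$ be admissible. Then $S^i(\pi)$ is an admissible representation of $J$, it vanishes for $i>2d$, and the action of $W_F$ on it extends continuously to $\sG_F$. It is unchanged if $C$ is replaced by a complete algebraically closed extension $C'$. If $R=\F_p$, the map
$$S^i(\pi)\otimes\sO_{C'}/p\to H^i(\PP_{C'},\sF_\pi\otimes\sO^+/p)$$
is an almost isomorphism.
\end{theorem}

Here is what we prove.

\begin{theorem}\label{main0}
Let $\Pi$ be a locally cofree representation of $G$.
\begin{enumerate}
\item For every open subgroup $J'\subset J$ and every admissible representation $\pi$ of $G$, the functor $S$ induces a bijection
$$\Hom_G(\Pi,\pi)\iso\Hom_{\mathrm D(J')}(S(\Pi),S(\pi))^{W_F}.$$
\item There is a natural $G$-equivariant isomorphism
$$\Pi^\vee\iso H^0(\HH_C,S(\Pi)^\vee)^{W_F}.$$
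\end{enumerate}
\end{theorem}

Derived categories disappear from the statement when $S(\Pi)$ sits in the middle degree, and one can then pass to $p$-adic coefficients. Let $A=\Z_p[[y_1,\dots,y_h]]$ with $h\geq0$, and let $\fa_k=(p^k,y_1^k,\dots,y_h^k)$. By a \emph{good family} we mean a finitely generated $A[[\GL_n(\sO_F)]]$-module $M$, with a compatible $A$-linear action of $G$, such that
\begin{itemize}
\item $M$ is flat over $A$, and the $\F_p$-representation $\overline\Pi=(M/\fa_1M)^\vee$ is locally cofree;
\item $S^i(\overline\Pi)=0$ for $i<d$.
\end{itemize}
We set $\V(M)=S^d(M^\vee)^\vee$. Cohomology of $\HH_C$ with coefficients in such an $A$-module means the inverse limit of the cohomologies of its reductions modulo $\fa_k$.

\begin{corollary}\label{families}
Let $J'\subset J$ be a compact open subgroup.
\begin{enumerate}
\item The functor $\V$, from good families to finitely generated $A[[J']]$-modules with a commuting action of $\sG_F$, is fully faithful.
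\item For every good family, $M\simeq H^{n-1}(\HH_C,\V(M))^{W_F}$.
\end{enumerate}
\end{corollary}

\begin{corollary}\label{JL}
Let $M$ be a good family with a commuting action of a commutative $A$-algebra $T$. Suppose that $S^d(M^\vee)\simeq\rho\otimes_T\tau$ as a $T[\sG_F\times J]$-module, where $\rho$ is a representation of $\sG_F$ on a finite free $T$-module and $\tau$ is a $T[J]$-module. Then
$$M\simeq\Hom_{T[W_F]}\big(\rho,H^{n-1}(\HH_C,\tau^\vee)\big).$$
If $(M',\tau')$ is a second such pair, with the same $T$ and $\rho$, and if $\tau\simeq\tau'$ as $T[J']$-modules for some open subgroup $J'\subset J$, then $M\simeq M'$.
\end{corollary}

\begin{remark}
The first condition in the definition of a good family holds for the completed homology of definite groups and for the patched modules of \cite{CEGGPS}. For $n=2$ the second one says that $\overline\Pi^{\SL_2(F)}=0$. The factorization $\rho\otimes_T\tau$ is proved in \cite[Th.\ 1.4]{SLT} for non-Eisenstein completed cohomology of definite quaternion algebras, so Corollary \ref{JL} applies to it over every $F$. For $n>2$ and representations of global origin, the two hypotheses become statements on unitary Shimura varieties, which are studied in \cite{CS} and \cite{Liu}. None of these global results enters our proofs.
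\end{remark}

\begin{remark}
We record what is not proved here.
\begin{enumerate}
\item Some hypothesis on $\Pi$ is needed for the method. Theorem \ref{main} below also computes the invariants under $I_F$, and it fails for the trivial representation. Indeed, the powers of $c_1(\sO(1))$ split $S(\F_p)$ into $n$ summands, whose projectors are fixed by $I_F$.
\item Locally cofree representations are large, and Hecke eigenspaces are not expected to be among them. The theorem recovers an eigenspace only through a family containing it. It does not show that $S(\pi)\neq0$ for every irreducible $\pi$.
\item We do not describe the essential image of $\V$, and we do not prove that patched modules are independent of global choices. Corollary \ref{JL}, where it applies, reduces the latter question to one about modules over a compact group.
\end{enumerate}
\end{remark}

\subsection{The proof of the main result}
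Assume that $R=\F_p$.

\subsubsection{The geometric part}
Restriction of cohomology classes to points of $\PP$ gives a distinguished triangle
$$\sK\to\sL_{S(\Pi)}\to\Pi$$
of $G$-equivariant complexes on $\HH$. By adjunction, the theorem comes down to showing that $\sK$ has no negative $\Ext$ groups with values in a constant sheaf, and no nonzero Galois invariant map to one. The passage from $J$ to $J'$ costs nothing, because the connected components of the Drinfeld coverings are known.

As in \cite{CDHN}, we embed the period domain in its flag variety and work with compact supports. Mann's duality theorem \cite{Mann} then bounds the maps from $\sK$ to constant sheaves by the cohomology of $\sK\otimes\sO^+/p$ in degrees $\geq2d$. This is the cohomology of the complement of the diagonal in $(\sM\times\PP)/J$, a space of dimension $2d$, with coefficients in $\sF_\Pi\otimes\sO^+/p$.

The $G$-torsor $(\sM\times\sM)/J$ above this complement has perfectoid residue fields. Since $\Pi$ is locally cofree, the cohomology almost vanishes above degree $2d$. This use of perfectoidness is due to Scholze \cite[Th.\ 3.2]{SLT}, and was applied to quotients of $\sM$ by Ludwig \cite{Lud}. The space $(\sM\times\PP)/J$ is a piece of the convolution of a Hecke correspondence with its transpose, as in \cite{FS}.

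\subsubsection{The Galois-theoretic part}
Over $C$ the argument stops one degree too early: the group in degree $2d$ accounts for the endomorphisms of $S(\Pi)$ given by the Galois group itself. To remove it we prove the vanishing over $\breve F$, where one would expect an extra degree. Every class of degree $2d$ is then a trace from arbitrarily high in the cyclotomic tower. Tate's estimates show that no equivariant linear form with values in $\sO_C/p$ can detect such a class.

We therefore need the residue fields to be perfectoid \emph{before} any extension of scalars. A point $(m_1,m_2)$ of $\sM\times\sM$ gives a matrix $m_1^{-1}m_2$ of functions on the Fargues--Fontaine curve, with a simple pole. Its entries make the residue field perfectoid after adjoining $\mu_{p^\infty}$. Its polar part is a period of the cyclotomic character. We conclude with the following criterion.

\begin{proposition}\label{criterion}
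Let $k$ be a complete valued extension of $\Q_p$, and let $\chi$ be the cyclotomic character of $\sG_k$. Suppose that the completion of $k(\mu_{p^\infty})$ is perfectoid, and that there is $a\neq0$ in the completion of $\overline k$ with $\sigma(a)=\chi(\sigma)a$ for all $\sigma\in\sG_k$. Then $k$ is perfectoid.
\end{proposition}

This is in the spirit of Sen's theorem relating Hodge--Tate weights to ramification. See \cite{He} for geometric forms of that theorem, which we do not use.

\section{A criterion for perfectoidness}

We prove Proposition \ref{criterion}, and then a vanishing statement for Galois cohomology.

\subsection{Notation}
Valued fields are extensions of $\Q_p$ with a real valuation $v$ such that $v(p)=1$. We write $\fm_k$ for the maximal ideal of $\sO_k$, and we set $\fn_k=\fm_k/p\fm_k$. For $k$ complete we use three standard facts.
\begin{enumerate}
\item[(F1)] If $x\in\widehat{\overline k}$ and $v(\sigma x-x)\geq c$ for all $\sigma\in\sG_k$, there is $x_0\in k$ with $v(x-x_0)\geq c-2$ \cite{Ax}. In particular, the fixed field of a closed subgroup $\Gamma\subset\sG_k$ is the completion of an algebraic extension of $k$, and its absolute Galois group is $\Gamma$.
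\item[(F2)] If $k$ is perfectoid, so is the completion of any algebraic extension, and $\fm_k\subset\Tr(\sO_{k'})$ for every finite extension $k'/k$ (\cite[Sec.\ 6.6]{GR}, \cite[Sec.\ 3, 5]{SPerf}).
\item[(F3)] If $\Omega_{\sO_{\overline k}/\sO_k}=0$, then $k$ is perfectoid \cite[Prop.\ 6.6.2, Prop.\ 6.6.6]{GR}.
\end{enumerate}

\subsection{The proof of the criterion}

\begin{lemma}\label{bounded}
Let $k$ be complete. Suppose that there is an integer $c$ such that $p^c\in\Tr_{k'/k}(\sO_{k'})$ for every finite extension $k'/k$. Then $k$ is perfectoid.
\end{lemma}

\begin{proof}
Since $k$ is complete, $k'$ has a basis $(e_i)$ with $0\leq v(e_i)<1$ and
$$v\Big(\sum a_ie_i\Big)\leq1+\min_iv(a_ie_i)\qquad(a_i\in k).$$
Thus $p^2\sO_{k'}\subset\bigoplus\sO_ke_i$, and the dual basis $(e_i^*)$ for the trace form satisfies $\Tr(p^2e_i^*\sO_{k'})\subset\sO_k$. If we had $v(p^2e_i^*)\leq-c-1$, the hypothesis would give $p^{-1}\in\sO_k$. Hence $p^{c+3}e_i^*\in\sO_{k'}$.

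The element $\sum e_i\otimes p^{c+3}e_i^*$ of $\sO_{k'}\otimes_{\sO_k}\sO_{k'}\subset k'\otimes_kk'$ is $p^{c+3}$ times the diagonal idempotent. It kills the kernel of the multiplication map, and its image under this map is $p^{c+3}$. So $p^{c+3}$ kills $\Omega_{\sO_{k'}/\sO_k}$ for every $k'$, hence it kills $\Omega_{\sO_{\overline k}/\sO_k}$. The latter module is $p$-divisible, because every element of $\sO_{\overline k}$ is a $p$-th power. It is therefore zero, and (F3) applies.
\end{proof}

\begin{proof}[Proof of Proposition \ref{criterion}]
We first write $k(\mu_{p^\infty})$ as an increasing union of finite extensions $k_j$ such that all the ideals $\Tr_{k_j/k}(\sO_{k_j})$ contain a fixed power $p^{c_0}$. This is obvious if $k(\mu_{p^\infty})/k$ is finite, so assume that it is infinite.

By (F1), $a$ lies in the completion $k_\infty$ of $k(\mu_{p^\infty})$. Choose a finite subextension $k_0$ containing an element $a_0$ with $v(a/a_0-1)\geq2$, and such that $\Gal(k(\mu_{p^\infty})/k_0)\simeq\Z_p$. Let $\gamma$ be a topological generator of this group, and let $k_j$ be the fixed field of $\gamma^{p^j}$. The element
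$$z=\log(a/a_0)/\log\chi(\gamma)\in k_\infty$$
satisfies $\gamma z=z+1$. Hence $v(\sigma z-z)\geq j$ for $\sigma\in\sG_{k_j}$, and (F1) gives $z_j\in k_j$ with $v(z-z_j)\geq j-2$. Set
$$u_j=p^{-j}(\gamma-1)(z-z_j)=p^{-j}\big(1-(\gamma-1)z_j\big).$$
The first expression shows that $v(u_j)\geq-2$. The second one shows that $u_j\in k_j$ and $\Tr_{k_j/k_0}(u_j)=1$. So $\Tr_{k_j/k}(\sO_{k_j})\supset p^2\Tr_{k_0/k}(\sO_{k_0})$, which gives $c_0$.

Now let $k'/k$ be finite. By (F2) for $k_\infty$, and by density of $\bigcup_j k'k_j$ in $k'k_\infty$, we have $p\in\Tr_{k'k_j/k_j}(\sO_{k'k_j})$ for $j$ large. It follows that
$$p^{c_0+1}\in\Tr_{k'k_j/k}(\sO_{k'k_j})\subset\Tr_{k'/k}(\sO_{k'}),$$
and Lemma \ref{bounded} finishes the proof.
\end{proof}

\subsection{A vanishing result}

\begin{lemma}\label{point}
Let $\Gamma$ be a profinite group of finite $p$-cohomological dimension, acting continuously on a complete algebraically closed field $C'$. Let $r:\Gamma\to\SL_n(F)$ be a continuous homomorphism. Suppose that $\ker r=\sG_k$ for a perfectoid subfield $k$ with $\widehat{\overline k}=C'$. Then, for every locally cofree $\F_p$-representation $\Pi$ of $G$ and every smooth $\F_p[\Gamma]$-module $N$,
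$$H^i(\Gamma,\Pi\otimes N\otimes\fn_{C'})=0\qquad(i>0).$$
\end{lemma}

\begin{proof}
By (F2), $H^i(\sG_k,N\otimes\sO_{C'}/p)$ is killed by $\fm_k$ for $i>0$. The ideal $\fm_k$ is flat and idempotent, and $\fn_{C'}=\fm_k\otimes_{\sO_k}\sO_{C'}/p$. Hence $H^i(\sG_k,N\otimes\fn_{C'})=0$ for $i>0$.

Choose an open pro-$p$ subgroup $K\subset\SL_n(F)$ over which $\Pi$ is injective, and let $\Gamma_1=r^{-1}(K)$. Then $\Pi|_K$ is a direct sum of copies of $\LC(K,\F_p)$, so $\Pi|_{\Gamma_1}$ is a direct sum of copies of $\LC(\Gamma_1/\sG_k,\F_p)$. Shapiro's lemma gives the statement for $\Gamma_1$.

Finally, let $N_1$ be the kernel of the surjection $\Ind_{\Gamma_1}^\Gamma N\to N$. By what precedes,
$$H^i(\Gamma,\Pi\otimes N\otimes\fn_{C'})\simeq H^{i+1}(\Gamma,\Pi\otimes N_1\otimes\fn_{C'})\qquad(i>0).$$
We iterate until the degree exceeds the cohomological dimension of $\Gamma$.
\end{proof}

\section{The two period domains}

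This section recalls known facts. We regard $\sM$ as a diamond over $\Spd\breve F$.

\subsection{The tower}\label{tower}
Let $C'$ be a complete algebraically closed extension of $\breve F$. Let $X_{C'}$ be the Fargues--Fontaine curve attached to $C'^\flat$ and $F$, with its point $\infty$ of residue field $C'$. Then $\sM(C')$ is the set of injective maps of vector bundles
$$m:\sO^n\to\sO(1/n)$$
whose cokernel has length one and is supported at $\infty$. The group $J=\mathrm{Aut}(\sO(1/n))$ acts by composition on the left, and $G$ acts by composition on the right. Continuous automorphisms of $C'$ over $\breve F$ commute with both actions. In terms of the fiber of $m$ at $\infty$, the period maps are
$$\pi_\GH(m)=\operatorname{im}m(\infty),\qquad\pi_\HT(m)=\ker m(\infty).$$
The first is a hyperplane and the second is a line. The space $\HH$ is the complement of the $F$-rational hyperplanes in the projective space $\check\PP$ of lines of $\breve F^n$. It is open in $\check\PP$ and stable under specialization. The space $\sM_C$ is perfectoid. For these facts see \cite[Sec.\ 6, 7]{SW1} and \cite[Lect.\ 23, 24]{SW2}.

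The Weil descent datum extends the action of $I_F$ on $\sM_C$ to an action of $W_F$, commuting with $G\times J$. The set $\pi_0(\sM_C)$ is a torsor under $F^*$. The groups $G$, $J$, $W_F$ act on it through $\det$, the reduced norm $\Nrd$, and the reciprocity map $\rec:W_F\to F^*$, up to signs that will not matter \cite{Str}.

If $J'\subset J$ is open, $\Sigma=\sM/J'$ is a disjoint union of finite \'etale coverings of $\HH$, and $\pi_0(\Sigma_C)$ is a torsor under $F^*/\Nrd(J')$.

\subsection{Scholze's functor as a right adjoint}
Consider the stack
$$\sX=[\sM/G\times J]=[\PP/J]=[\HH/G]$$
and its projections $f:\sX\to[\Spd\breve F/G]$ and $g:\sX\to[\Spd\breve F/J]$. Over $C$, bounded below \'etale complexes on the two classifying stacks are complexes of smooth representations, and $S=\R g_*f^*$. See \cite[Sec.\ 1.2]{HM} for $R=\F_p$; the general case follows by d\'evissage. The map $g$ is quasi-compact and quasi-separated, so $\R g_*$ commutes with quasi-pro-\'etale base change \cite[Sec.\ 16]{SDia}. This covers the passage from $\breve F$ to $C$, and from $J$ to $J'$.

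For $\Pi$ admissible, we complete the counit of the adjunction to a distinguished triangle on $\sX$:
\begin{equation}\label{triangle}
\sK(\Pi)\to g^*\R g_*f^*\Pi\to f^*\Pi .
\end{equation}
The complex $\sK(\Pi)$ is bounded and overconvergent (see the appendix), since the other two terms are. On $\HH_C$ the second map becomes $\sL_{S(\Pi)}\to\Pi$, with $\Pi$ a constant sheaf. We keep the notation $\sK(\Pi)$ for all pullbacks.

\section{The geometry away from the diagonal}

\subsection{Pairs of points of the tower}

\begin{proposition}\label{pairs}
Let $m_1,m_2\in\sM(C')$ with $\pi_\GH(m_1)\neq\pi_\GH(m_2)$. Let $E\subset C'$ be the smallest closed subfield containing $\breve F$ over which the lines $z_i=\pi_\HT(m_i)$ are defined, and assume that $C'=\widehat{\overline E}$. Let $\Gamma\subset\sG_E$ be a closed subgroup such that, for each $\sigma\in\Gamma$, there is $j_\sigma\in J$ with
$$\sigma(m_1)=j_\sigma m_1,\qquad\sigma(m_2)=j_\sigma m_2 .$$
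Then $k=(C')^\Gamma$ is perfectoid.
\end{proposition}

\begin{proof}
We check the hypotheses of Proposition \ref{criterion}. Let $k_\infty$ be the completion of $k(\mu_{p^\infty})$.

We use the period rings $B_e$ and $B^+_{\rm dR}$ of $C'$, the map $\theta:B_{\rm dR}^+\to C'$, and the period $t$ of $\chi$. Recall the following from \cite{FF}. The curve $X_{C'}$ is the base change to $F$ of the curve for $\Q_p$. The function $t$ has a simple zero at finitely many points of $X_{C'}$, one of which is $\infty$, and the complement of these points is $\operatorname{Spec}(F\otimes_{\Q_p}B_e)$. Finally, there is a Galois equivariant bijection
$$1+\fm_{C'^\flat}\iso U:=tB_e\cap B_{\rm dR}^+,\qquad u\mapsto\log[u],$$
and $\theta(\log[u])=\log u^\sharp$.

The matrix $b=m_1^{-1}m_2$ is regular away from $\infty$ and has at most a simple pole there. The same holds for $b^{-1}$. Hence $tb$ and $tb^{-1}$ have entries in $F\otimes_{\Q_p}U$. Expanding these entries in a $\Q_p$-basis of $F$, we get finitely many elements $u_\alpha\in1+\fm_{C'^\flat}$.

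The hypothesis on $\Gamma$ says that it fixes $b$. So $\Gamma\cap\ker\chi$ fixes the $u_\alpha$, and the elements $(u_\alpha^{1/p^s})^\sharp$, $s\geq0$, lie in $k_\infty$. Let $P\subset k_\infty$ be the closed subfield that they generate over $\breve F(\mu_{p^\infty})$. It is the completed residue field of a point of a perfectoid torus, so it is perfectoid \cite[Cor.\ 6.7]{SPerf}.

Let $\beta\in\mathrm M_n(C')$ be the value of $tb$ at $\infty$. Its entries are $F$-linear combinations of the $\log u_\alpha^\sharp$, so they lie in $P$. We have
$$\beta=(tm_1^{-1})(\infty)\circ m_2(\infty).$$
In suitable bases over $B^+_{\rm dR}$, the matrix of $m_1$ is $\operatorname{diag}(t,1,\dots,1)$. Thus $(tm_1^{-1})(\infty)$ has rank one, with kernel $\pi_\GH(m_1)$ and image $z_1$. Since $\pi_\GH(m_2)\neq\pi_\GH(m_1)$, the matrix $\beta$ is nonzero and its image is $z_1$. So $z_1$ is defined over $P$. The same argument with $b^{-1}$ shows that $z_2$ is defined over $P$.

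We obtain $E\subset P\subset k_\infty$. By (F1), $k_\infty$ is the completion of an algebraic extension of $P$, and by (F2) it is perfectoid. Moreover $\sigma(\beta)=\chi(\sigma)\beta$ for $\sigma\in\Gamma$, so we can take for $a$ any nonzero entry of $\beta$.
\end{proof}

\subsection{The stalks of $\sK(\Pi)$}

\begin{proposition}\label{stalk}
Let $R=\F_p$ and let $\Pi$ be locally cofree. Let $z$ be a rank one point of $\HH$, with completed residue field $E_z$, and let $C_z=\widehat{\overline E}_z$. For every smooth $\F_p[\sG_{E_z}]$-module $N$,
$$H^i\big(\sG_{E_z},\sK(\Pi)_{\bar z}\otimes N\otimes\fn_{C_z}\big)=0\qquad(i>d).$$
\end{proposition}

\begin{proof}
\emph{Step 1: the fiber at $z$.} Let $q:Y\to\Spd E_z$ be the base change of $g$ along $\Spd E_z\to\sX\to[\Spd\breve F/J]$. Choose a lift $m_1\in\sM(C_z)$ of $z$, and write $\sigma(m_1)=j_\sigma m_1$ for $\sigma\in\sG_{E_z}$. Then
$$Y=\PP_{C_z}/\sG_{E_z},$$
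where $\sigma$ acts on points by $x\mapsto j_\sigma^{-1}\sigma(x)$. The map $\PP_{C_z}\to Y$ is a torsor under a profinite group. So $Y$ is a spatial diamond \cite[Prop.\ 11.24]{SDia}, and $|Y|=|\PP_{C_z}|/\sG_{E_z}$ has Krull dimension at most $d$.

The sheaf $\sF_\Pi$ descends to $Y$. The point $\pi_\GH(m_1)$ defines the diagonal section $s$ of $q$, which is a closed immersion. Let $\iota$ be the inclusion of its complement.

Let $\sL$ be the pullback of $g^*\R g_*f^*\Pi$ to $\Spd E_z$, and let $\sN$ be the sheaf of Section \ref{sheafN}. The base change map gives
$$\sL\otimes\sN\to\R q_*(\sF_\Pi\otimes\sN).$$
It is an isomorphism: its geometric stalk is the almost isomorphism of Theorem \ref{scholze} for $C'=C_z$, tensored with $\fm_{C_z}$. It identifies the counit in \eqref{triangle} with restriction along $s$. Taking fibers of these two maps, and tensoring with $N$, we find
$$\R\Gamma\big(\sG_{E_z},\sK(\Pi)_{\bar z}\otimes N\otimes\fn_{C_z}\big)\simeq\R\Gamma\big(Y,\iota_!\iota^*\sF_\Pi\otimes q^*N\otimes\sN\big).$$
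The sheaf on the right is overconvergent. By Lemma \ref{cd}, it is enough to prove that
\begin{equation}\label{goal}
H^i(\Gamma_y,\Pi\otimes N\otimes\fn_{C_y})=0\qquad(i>0)
\end{equation}
for every maximal point $y=\Spd C_y/\Gamma_y$ of $Y$ outside the diagonal.

\emph{Step 2: the group $\Gamma_y$.} Lift $y$ to a point of $\PP_{C_z}$, with completed residue field $E_y$. Then $C_y=\widehat{\overline E}_y$, and we get a point $x\in\PP(C_y)$ different from $\pi_\GH(m_1)$. The group $\Gamma_y$ consists of the continuous automorphisms $\sigma$ of $C_y$ over $E_z$ such that $\sigma(x)=j_\sigma x$. It is an extension of a closed subgroup of $\sG_{E_z}$ by $\sG_{E_y}$. The fields $E_z$ and $E_y$ are completions of finitely generated extensions of $\breve F$ and $C_z$. Hence $\Gamma_y$ has finite $p$-cohomological dimension.

Choose $m_2\in\sM(C_y)$ above $x$. There is a continuous homomorphism $r:\Gamma_y\to G$ with
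$$\sigma(m_1)=j_\sigma m_1,\qquad\sigma(m_2)=j_\sigma m_2\,r(\sigma),$$
and $\Gamma_y$ acts on the stalk $\Pi$ of $\sF_\Pi$ through $r$. The matrix $b=m_1^{-1}m_2$ satisfies $\sigma(b)=b\,r(\sigma)$. Its determinant has neither zeros nor poles, so it lies in $F^*$ and is fixed by $\sigma$. Therefore $r$ takes values in $\SL_n(F)$.

\emph{Step 3: the kernel of $r$.} Let $E\subset C_y$ be attached to $(m_1,m_2)$ as in Proposition \ref{pairs}, and let $C_0\subset C_y$ be the completion of its algebraic closure. Since $E\supset E_z$, we have $C_0\supset C_z$. The point $\pi_\HT(m_2)\in\HH(C_0)$ lifts to $\sM(C_0)$, and any two lifts differ by an element of $J$. So $m_2$, and with it $x$, is defined over $C_0$. It follows that $C_0=C_y$.

The group $\ker r$ fixes $\pi_\HT(m_1)$ and $\pi_\HT(m_2)$, so it is a closed subgroup of $\sG_E$. It satisfies the hypothesis of Proposition \ref{pairs}, hence it is the absolute Galois group of a perfectoid field. Now \eqref{goal} is Lemma \ref{point}.
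\end{proof}

We also need the following form of the last assertion of \cite[Th.\ 3.2]{SLT}.

\begin{lemma}\label{top}
If $\Pi$ is locally cofree, then $S^i(\Pi)=0$ for $i>d$.
\end{lemma}

\begin{proof}
We may assume that $R=\F_p$. Let $r$ be the monodromy of $\pi_\GH$ at a rank one point of $\PP_C$. Its image fixes a connected component of $\sM_C$, so it lies in $\SL_n(F)$. Its kernel is the absolute Galois group of a completed residue field of the perfectoid space $\sM_C$. Lemmas \ref{point} and \ref{cd} give $H^i(\PP_C,\sF_\Pi\otimes\sN)=0$ for $i>d$. By Theorem \ref{scholze}, this group is $S^i(\Pi)\otimes\fn_C$.
\end{proof}

\section{Duality and Galois invariants}

Call a vector of an $I_F$-module \emph{smooth} if it is fixed by an open subgroup.

\begin{proposition}\label{invariants}
Let $Z$ be a smooth proper rigid space over $\breve F$ of pure dimension $d$. Let $\sA$ be a bounded overconvergent complex of \'etale $\F_p$-sheaves on $Z$. Suppose that
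\begin{equation}\label{hyp}
H^i(Z,\sA\otimes N\otimes\sN)=0\qquad(i>2d)
\end{equation}
for every finite smooth $\F_p[I_F]$-module $N$. Then, for every $\F_p$-vector space $V$, we have $\Ext^i_{Z_C}(\sA,V)=0$ for $i<0$, and $\Hom_{Z_C}(\sA,V)$ has no nonzero smooth vector.
\end{proposition}

\begin{proof}
By Shapiro's lemma, \eqref{hyp} holds over every finite extension $L$ of $\breve F$. Passing to the limit over $L$, we get $H^i(Z_C,\sA\otimes\sN)=0$ for $i>2d$, and
$$Q:=H^{2d}(Z_C,\sA\otimes\sN)=\varinjlim_LQ_L,\qquad Q_L:=H^{2d}(Z_L,\sA\otimes\sN).$$
Proposition \ref{duality} gives the vanishing of the negative $\Ext$ groups, and an equivariant injection
$$\Hom_{Z_C}(\sA,V)\hookrightarrow\Hom_{\sO_C}(Q(d),V\otimes\sO_C/p).$$
The twist is trivial on an open subgroup of $I_F$, and we can compose with linear forms on $V$. So it remains to show that an $\sO_C$-linear map $\lambda:Q\to\sO_C/p$ which commutes with $\sG_L$, for some $L$, is zero.

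Let $w\in Q$. Enlarging $L$, we may assume that $w$ comes from $Q_L$, and that $\lambda(w)$ is the class of some $a\in\sO_L$. Let $L_s=L(\mu_{p^s})$, with uniformizer $\varpi_s$, and let $L_\infty=\bigcup_sL_s$. We use two results of Tate \cite[Sec.\ 3.1, 3.2]{Tate}:
\begin{itemize}
\item every element of $\fm_{L_\infty}$ is the trace of an integer of any given finite extension of $L_\infty$;
\item the normalized traces $T_s:L_\infty\to L_s$ satisfy $v(T_sx)\geq v(x)-\varepsilon_s$, with $\varepsilon_s\to0$.
\end{itemize}

Take $s$ so large that $[L_{s+1}:L_s]=p$, and let $\gamma\in\sG_{L_s}$ generate $\Gal(L_{s+1}/L_s)$. Apply \eqref{hyp} over $L_s$, in degree $2d+1$, to the augmentation ideal of $\F_p[\Gal(L_{s+1}/L_s)]$. It shows that the corestriction $Q_{L_{s+1}}\to Q_{L_s}$ is surjective. So $w=\sum_{i=0}^{p-1}\gamma^iw'$ for some $w'\in Q$ fixed by $\sG_{L_{s+1}}$.

Lift $\lambda(w')$ to $x\in\sO_{\overline L}$; its class modulo $p$ is fixed by $\sG_{L_\infty}$. Choose a finite Galois extension of $L_\infty$ containing $x$, and an integer $y$ of this extension with trace $\varpi_s$. Then $x'=\Tr(xy)$ lies in $\sO_{L_\infty}$, and $x'\equiv\varpi_sx$ modulo $p$. Hence
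$$\varpi_sa=\sum_{i=0}^{p-1}\gamma^ix'+px'',\qquad x''\in\sO_{L_\infty}.$$
Applying $T_s$ gives $\varpi_sa=p\,T_s(x'+x'')$, so that $v(a)\geq1-\varepsilon_s-v(\varpi_s)$. Letting $s$ go to infinity, we obtain $v(a)\geq1$, that is, $\lambda(w)=0$.
\end{proof}

\section{The main result}

\subsection{The setup}
Let $J'\subset J$ and $W'\subset W_F$ be open subgroups, and set
$$G'=\{x\in G\mid\det x\in\Nrd(J')\rec(W')\}.$$
This is an open subgroup of $G$ containing $\SL_n(F)$. It is equal to $G$ if $J'=J$ or if $W'=W_F$. Theorem \ref{main0} is the case $W'=W_F$ of the following statement.

\begin{theorem}\label{main}
Let $\Pi$ be a locally cofree representation of $G$.
\begin{enumerate}
\item Let $\pi$ be admissible. Then $\Hom_{\mathrm D(J')}(S(\Pi),S(\pi)[i])=0$ for $i<0$, and the choice of a connected component of $\sM_C$ determines an isomorphism
$$\Hom_{G'}(\Pi,\pi)\iso\Hom_{\mathrm D(J')}(S(\Pi),S(\pi))^{W'}.$$
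On $\Hom_G(\Pi,\pi)$ it is the map induced by $S$.
\item The map $\sL_{S(\Pi)}\to\Pi$ induces a $G$-equivariant isomorphism $\Pi^\vee\iso H^0(\HH_C,S(\Pi)^\vee)^{W'}$.
\end{enumerate}
\end{theorem}

\subsection{The key vanishing}
Set $\sK=\sK(\Pi)$, $\Sigma=\sM/J'$, and $\sX'=[\Sigma_C/G]=[\PP_C/J']$.

\begin{proposition}\label{key}
Let $\Pi$ be locally cofree.
\begin{enumerate}
\item For every $R$-module $V$, we have $\Ext^i_{\Sigma_C}(\sK,V)=0$ for $i<0$, and $\Hom_{\Sigma_C}(\sK,V)$ has no nonzero smooth vector.
\item For every representation $\pi$ of $G$, we have $\Ext^i_{\sX'}(\sK,f^*\pi)=0$ for $i<0$, and $\Hom_{\sX'}(\sK,f^*\pi)$ has no nonzero smooth vector.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The class of modules $V$ for which the statement holds is stable under extensions, so we may assume that $pV=0$. Since $\Pi$ is free over $R$ and $S$ has finite cohomological dimension, $\sK(\Pi)\otimes^{\rm L}_R\F_p=\sK(\Pi/p)$. This reduces us to the case $R=\F_p$.

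Let $e:\Sigma\to\HH$ be the projection and $j:\HH\to\check\PP$ the inclusion. Set
$$\sA=j_!e_!e^*\sK=j_!(\sK\otimes e_!\F_p),\qquad\text{so that}\qquad\Ext^i_{\Sigma_C}(\sK,V)=\Ext^i_{\check\PP_C}(\sA,V).$$
The sheaf $e_!\F_p$ is a direct sum of finite local systems, and $\HH$ is stable under specialization in $\check\PP$. Hence $\sA$ is bounded and overconvergent.

Let $N$ be a finite smooth $\F_p[I_F]$-module. The stalks of $\sA\otimes N\otimes\sN$ vanish outside $\HH$. At a rank one point $z$ of $\HH$, the Galois cohomology of the stalk vanishes in degrees $>d$, by Proposition \ref{stalk} applied to $(e_!\F_p)_{\bar z}\otimes N$. Lemma \ref{cd} now gives \eqref{hyp} for $Z=\check\PP$, and we conclude by Proposition \ref{invariants}.

(2) By descent along $\Sigma_C\to\sX'$, the complex $\R\Hom_{\sX'}(\sK,f^*\pi)$ is the totalization of the complexes $\R\Hom_{\Sigma_C\times G^k}(\sK,\pi)$, $k\geq0$. Write $G^k$ as a disjoint union of profinite sets $B$. Then the $k$-th complex is $\prod_B\R\Hom_{\Sigma_C}(\sK,\LC(B,\pi))$. By (1), it has no cohomology in negative degrees. So the same is true of the totalization, and $\Hom_{\sX'}(\sK,f^*\pi)$ injects into $\Hom_{\Sigma_C}(\sK,\pi)$. We apply (1) once more.
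\end{proof}

\subsection{End of the proof of Theorem \ref{main}}
(1) By adjunction,
$$\R\Hom_{\mathrm D(J')}(S(\Pi),S(\pi))=\R\Hom_{\sX'}(g^*\R g_*f^*\Pi,f^*\pi).$$
The triangle \eqref{triangle} and Proposition \ref{key}(2) show that this complex has no cohomology in negative degrees. They also give a $W_F$-equivariant exact sequence
$$0\to\Hom_{\sX'}(f^*\Pi,f^*\pi)\to\Hom_{\mathrm D(J')}(S(\Pi),S(\pi))\to\Hom_{\sX'}(\sK,f^*\pi).$$
Since $W'$ contains an open subgroup of $I_F$, the last term has no nonzero $W'$-invariants. The first two terms thus have the same $W'$-invariants.

On $\Sigma_C$ the sheaves $f^*\Pi$ and $f^*\pi$ are constant. So the first term is the module of $G$-equivariant functions $\pi_0(\Sigma_C)\to\Hom_R(\Pi,\pi)$, and $W_F$ acts on it through $\pi_0(\Sigma_C)$. By Section \ref{tower}, the choice of a component identifies $\pi_0(\Sigma_C)/W'$ with $G/G'$. The invariants are therefore $\Hom_{G'}(\Pi,\pi)$. A $G$-equivariant map $u$ corresponds to the constant function $f^*u$, which is sent to $S(u)$ by naturality of the counit.

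(2) In the same way, Proposition \ref{key}(1) for $J'=J$ gives a $G\times W_F$-equivariant exact sequence
$$0\to\Hom_{\HH_C}(\Pi,R)\to H^0(\HH_C,S(\Pi)^\vee)\to\Hom_{\HH_C}(\sK,R),$$
whose last term has no nonzero $W'$-invariants. As $\HH_C$ is connected, the first term is $\Pi^\vee$, with the trivial action of $W_F$. \qed

\subsection{The case of families}

\begin{proof}[Proof of Corollary \ref{families}]
Let $M$ be a good family, and set $\Pi_k=(M/\fa_kM)^\vee=M^\vee[\fa_k]$. By flatness, for every open ideal $\fa\subset A$, the representation $M^\vee[\fa]$ is a finite successive extension of copies of $\overline\Pi$. Since $A/\fa_k$ is free over $\Z/p^k$, it follows that $\Pi_k$ is locally cofree for $R=\Z/p^k$.

By hypothesis and Lemma \ref{top}, $S^i(\overline\Pi)=0$ for $i\neq d$. The functors $S^i$ commute with filtered colimits, so $S^i(M^\vee[\fa])=0$ for $i\neq d$ and for every ideal $\fa$. Each element of the regular sequence $p^k,y_1^k,\dots,y_h^k$ acts surjectively on the common kernel in $M^\vee$ of the preceding ones. The resulting short exact sequences give
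$$S^d(\Pi_k)=S^d(M^\vee)[\fa_k],\qquad\text{that is,}\qquad\V(M)/\fa_k=S^d(\Pi_k)^\vee .$$
By Theorem \ref{scholze} and the topological Nakayama lemma, $\V(M)$ is finitely generated over $A[[J']]$.

Let $M'$ be a second good family. Since $S(\Pi_k)=S^d(\Pi_k)[-d]$ and $W_F$ is dense in $\sG_F$, Theorem \ref{main0} reads
$$\Hom_G(\Pi'_k,\Pi_k)\iso\Hom_{J'\times\sG_F}(S^d(\Pi'_k),S^d(\Pi_k)),\qquad\Pi_k^\vee\iso H^d(\HH_C,S^d(\Pi_k)^\vee)^{W_F}.$$
The first bijection is induced by a functor, so it matches the $A$-linear maps on the two sides. Both claims follow by taking the limit over $k$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{JL}]
We have $\V(M)=\Hom_T(\rho,\tau^\vee)$, with $\rho$ finite free over $T$. Hence
$$H^d(\HH_C,\V(M))=\Hom_T(\rho,H^d(\HH_C,\tau^\vee)),$$
and the formula follows from Corollary \ref{families}(2). For the last claim we may shrink $J'$ so that it is compact. An isomorphism $\tau\simeq\tau'$ of $T[J']$-modules gives an isomorphism $\V(M)\simeq\V(M')$ commuting with $A[[J']]$ and $\sG_F$, and Corollary \ref{families}(1) applies.
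\end{proof}

\appendix
\section{Overconvergent sheaves}

This appendix collects the general facts on \'etale cohomology used above. An \'etale complex on a diamond is \emph{overconvergent} if, for every geometric point $\Spa(C',C'^+)$, its stalks at the closed point and at the generic point agree.

\subsection{The sheaf $\sN$}\label{sheafN}
On a locally spatial diamond over $\Spd\Q_p$, let $\sO^{\circ\circ}\subset\sO^+$ be the sheaf of topologically nilpotent functions on the untilt, and set $\sN=\sO^{\circ\circ}/p\sO^{\circ\circ}$. Over $C$ we have $\sN=\fm_C\otimes_{\sO_C}\sO^+/p$. So, like $\sO^+/p$ (see \cite[Sec.\ 2.1]{PY}), it is an \'etale sheaf compatible with quasi-pro-\'etale pullback. Its stalk at a quasi-pro-\'etale geometric point $\Spa(C',C'^+)$ is $\fn_{C'}$, hence it is overconvergent. It replaces almost mathematics over the discretely valued field $\breve F$.

\subsection{Cohomological dimension}
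A maximal point $y$ of a spatial diamond defines a subdiamond $\Spd C_y/\Gamma_y$. Here $C_y$ is complete and algebraically closed, and $\Gamma_y$ is a profinite group acting continuously and faithfully on it \cite[Prop.\ 21.9]{SDia}. The next lemma is a variant of the bounds in \cite[Sec.\ 21]{SDia}.

\begin{lemma}\label{cd}
Let $Y$ be a spatial diamond such that $|Y|$ has Krull dimension at most $d$. Let $\sB$ be a bounded overconvergent complex of $\F_p$-sheaves on $Y$. Suppose that $H^i(\Gamma_y,\sB_{\bar y})=0$ for all $i>c$ and all maximal points $y$. Then $H^i(Y,\sB)=0$ for $i>c+d$.
\end{lemma}

\begin{proof}
Let $\nu$ be the projection from the \'etale site to $|Y|$. The stalk of $\R\nu_*\sB$ at $x$ is $\R\Gamma(Y_x,\sB)$, where $Y_x$ is the localization at $x$. This localization has a unique maximal point $y$; let $u$ be its inclusion. The map $\sB\to\R u_*u^*\sB$ is an isomorphism on $Y_x$: by quasi-pro-\'etale base change this can be checked on geometric points, where it is the definition of overconvergence. So the stalk is $\R\Gamma(\Gamma_y,\sB_{\bar y})$, and $\R^i\nu_*\sB=0$ for $i>c$. Finally, a spectral space of Krull dimension at most $d$ has cohomological dimension at most $d$ \cite[Cor.\ 4.6]{Sch}.
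\end{proof}

\subsection{Duality}
The following is a direct consequence of the results of Mann. They are used in a similar way, for period domains, by Pignon-Ywanne \cite{PY}.

\begin{proposition}\label{duality}
Let $Z$ be smooth and proper over $\breve F$, of pure dimension $d$. Let $\sA$ be a bounded overconvergent complex of $\F_p$-sheaves on $Z$ such that $H^i(Z_C,\sA\otimes\sN)=0$ for $i>2d$. For every $\F_p$-vector space $V$, we have $\Ext^i_{Z_C}(\sA,V)=0$ for $i<0$, and there is an $I_F$-equivariant injection
$$\Hom_{Z_C}(\sA,V)\hookrightarrow\Hom_{\sO_C}\big(H^{2d}(Z_C,\sA\otimes\sN)(d),V\otimes\sO_C/p\big).$$
\end{proposition}

\begin{proof}
Let $q:Z_C\to\Spa(C,\sO_C)$ be the structure map. We use three properties of the categories of solid almost $\sO^+/p$-modules of \cite{Mann}.
\begin{enumerate}
\item The functor $-\otimes\sO^{+a}/p$, from overconvergent \'etale complexes to $\varphi$-modules, is fully faithful \cite[Th.\ 1.2.7]{Mann}.
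\item The functor $q_*$ has right adjoint $q^*(d)[2d]$, and this identification is obtained by base change from $\breve F$ \cite[Th.\ 1.2.4, 1.2.5, 1.2.6, 1.2.8]{Mann}.
\item The object $q_*(\sA\otimes\sO^{+a}/p)$ is the discrete almost complex $\R\Gamma(Z_C,\sA\otimes\sO^+/p)^a$ (\cite[Prop.\ 3.3.16]{Mann}, \cite[Sec.\ 4]{PY}).
\end{enumerate}
Let $\mathscr E=\R\Hom(\sA\otimes\sO^{+a}/p,V\otimes\sO^{+a}/p)$, computed without Frobenius structures. By (1), $\R\Hom_{Z_C}(\sA,V)$ is the fiber of a map $\varphi-1:\mathscr E\to\mathscr E$. By (2) and (3), there is an $I_F$-equivariant isomorphism
$$\mathscr E\simeq\R\Hom_{(\sO_C/p)^a}\big(\R\Gamma(Z_C,\sA\otimes\sO^+/p)^a(d)[2d],\,V\otimes(\sO_C/p)^a\big).$$
We have $\fm_C\otimes H^i(Z_C,\sA\otimes\sO^+/p)=H^i(Z_C,\sA\otimes\sN)$. So the first argument lies in degrees $\leq0$, and $\mathscr E$ lies in degrees $\geq0$. This gives the vanishing, and an injection $\Hom_{Z_C}(\sA,V)\hookrightarrow H^0(\mathscr E)$. The formula $\Hom(B_1^a,B_2^a)=\Hom_{\sO_C}(\fm_C\otimes B_1,B_2)$ for almost modules identifies $H^0(\mathscr E)$ with the target in the statement.
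\end{proof}

\end{document}
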